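\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\overline P}
\newenvironment{protocol}[1]{\par\medskip\hrule\smallskip\noindent\textbf{#1}\smallskip\hrule\begin{description}}{\end{description}\hrule\medskip}

\title{Linear-Time One-Way Secret-Key Agreement and Private Channel Coding with Optimal Scaling Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give explicit schemes for one-way secret-key agreement and for private channel coding that run in $O(N)$ word operations at blocklength $N$, including the construction of the code. When error and leakage must be at most $2^{-t}$, the key or message is shorter than $N$ times the optimal rate by at most $\sqrt{Nt}\,N^{O(1/\log\log N)}$ bits. In general a loss of order $\sqrt{Nt}$ is unavoidable. The schemes apply to all finite sources and wiretap channels and need no pre-shared randomness, and the wiretap code is semantically secure. Without an eavesdropper we obtain deterministically constructed linear-time codes with scaling exponent $2$ for every discrete memoryless channel.
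\end{abstract}

\section{Introduction}

Suppose that Alice and Bob hold correlated data, or are linked by a noisy channel, and that an eavesdropper Eve has an imperfect view of this resource. They can then establish a secret key or exchange a private message, and the best rates for doing so with one-way communication are known \cite{AC,CK}. Sutter, Renes and Renner \cite{SRR} reached these rates with strong secrecy and $O(N\log N)$ operations by using two layers of polarization. Their theorem does not say how fast the rate converges, and no efficient way of constructing their outer layer was found.

In this paper we treat running time, code construction and speed of convergence together. Our protocols take linear time, construction included, and their tradeoff between rate and failure probability is optimal up to a factor $N^{o(1)}$ in the gap to the limiting rate. Section~\ref{sec:bg} sets up the two problems, proves the polarization estimate we need, and compares our results with earlier ones. Section~\ref{sec:ska} contains the key agreement scheme and the algorithm that constructs it. Section~\ref{sec:pcc} turns the scheme into a wiretap code. Section~\ref{sec:disc} describes what remains open.

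\section{Background and Contributions}\label{sec:bg}

\subsection{Notation and Definitions}\label{sec:not}

Logarithms are binary, $u^i=(u_1,\dots,u_i)$, $\delta$ is the variational distance, and $\U$ is a uniform distribution. The source or channel is fixed and has finite alphabets. Constants may depend on it, but not on $N$ or $t$.

Running times count steps of a word RAM with $\Theta(\log N)$-bit words and unit-cost arithmetic \cite{Fur}. Algorithms know which of the given probabilities vanish and can read $O(\log N)$ leading bits of the others. Lengths defined through entropies are computed from these bits, and we ignore the resulting $O(1)$ changes. A randomized algorithm can draw a random word, or a sample from a fixed finite distribution, in one step.

For integers $N\ge4$ and $1\le t\le N$, put
\begin{equation}
\lambda=\log\frac{4N}{t},\qquad \Gamma_c=\sqrt{Nt}\,(\log N)^c\,2^{c\lambda/\log\lambda}\le\sqrt{Nt}\,N^{O(1/\log\log N)}.
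\end{equation}
Our theorems bound the loss by $\Gamma_c$ for some constant $c$. In the proofs we use
\[
\tau=t+\lceil2\log N\rceil,\qquad \varepsilon=N2^{-\tau},\qquad \Delta=\lceil\Gamma_{c_0}\rceil,
\]
where $c_0$ is a large constant and $c$ is larger still. The theorems are trivial when $\Gamma_c\ge N\log|\mathcal X|$, so we assume that $N$ is large and $\Delta\le N/\log^5N$. Then $\lambda\ge\log\log N$ and $\Delta\ge\sqrt{N\tau}\log N\ge\tau\log N$. By Hoeffding's inequality, a sum of at most $N$ bounded i.i.d.\ variables deviates from its mean by $\Delta/2$ with probability at most $2^{-\tau}$. Finally, $O(\varepsilon\log^2N)\le2^{-t}$, so we can afford $O(\log^2N)$ errors of size $O(\varepsilon)$.

We use four standard facts.
\begin{itemize}
\item[(F1)] Integers of $m\le N^{O(1)}$ bits can be multiplied in $O(m)$ steps \cite{Fur}.
\item[(F2)] A prime $p\in(N,2N]$ and a primitive root $\omega$ can be found in $O(N)$ steps. Pack $n\le N$ bits into symbols $c_i\in\F_p$ of $\lfloor\log N\rfloor$ bits each. The Reed--Solomon syndrome $(\sum_ic_i\omega^{ij})_{j=1}^{2\tau}$ allows any $\tau$ errors to be corrected. By (F1), the chirp transform and the fast Euclidean algorithm \cite{GG}, computing it and correcting the errors take $O(n+\tau\log^2N)$ steps.
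\item[(F3)] For a uniform seed $s=(s_1,s_2)$ of two $(m+r)$-bit integers, $g_s(x)=\lfloor((s_1x+s_2)\bmod 2^{m+r})/2^m\rfloor$ maps $m$-bit strings to uniform, pairwise independent $r$-bit strings \cite{Die}. By (F1) it takes linear time.
\item[(F4)] (Leftover hashing \cite{Ren}.) Let $f_s$ be two-universal with $r$-bit output and an independent seed $s$. Suppose that an event $\mathcal G$ satisfies $\sum_e\max_v\Pr[V=v,E=e,\mathcal G]\le2^{-k}$. Then
\[
\delta(P_{f_s(V),s,E},\U\times P_s\times P_E)\le\Pr[\mathcal G^{\mathsf c}]+2^{(r-k)/2}.
\]
Appending $j$ bits to $E$ lowers $k$ by at most $j$.
\end{itemize}

\subsection{Polarization Phenomenon}

A \emph{binary source} is a pair $(X,Y)$ with $X\in\F_2$. Its bias is the random variable $\xi=P(0|Y)-P(1|Y)$. Its entropy is $h=H(X|Y)=\E\,\eta(\xi)$, where
\begin{equation}\label{eq:eta}
\eta(\xi)=1-\sum_{k\ge1}\frac{\xi^{2k}}{2k(2k-1)\ln2}.
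\end{equation}
Let $B=\E\sqrt{1-\xi^2}$ and $T=\E|\xi|$, and let $P_e=(1-T)/2$ be the error probability of the best guess of $X$. From $1-\xi^2\le\eta\le\sqrt{1-\xi^2}$, $\eta\le1-\xi^2/2$ and Jensen's inequality,
\begin{equation}\label{eq:par}
B^2\le h\le B,\qquad T^2/2\le1-h\le T,\qquad 2P_e\le h\le2\sqrt{P_e}.
\end{equation}

A \emph{kernel} is an invertible binary $\ell\times\ell$ matrix $G$. With $U^\ell=GX^\ell$, the $i$th \emph{child} of the source is $(U_i,(U^{i-1},Y^\ell))$. Its parameters carry the index $i$, and $\sum_ih_i=\ell h$. We only use the kernels $G_a$ that represent multiplication by $a\in\F_{2^\ell}\setminus\{0\}$. For uniform $a$ and fixed $x\ne0$,
\begin{equation}\label{eq:univ}
\Pr[(G_ax)^i=0]\le2^{-i},\qquad \Pr[x\in\text{span of the first $i$ rows of }G_a]\le2^{i-\ell}.
\end{equation}
Indeed, $G_ax$ is uniform over the nonzero vectors, and so is each fixed nontrivial combination of rows. We measure polarization by
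\[
\varphi(h)=\Big(\log\frac1{h(1-h)}\Big)^{-1}\in[0,\tfrac12],\qquad \varphi(0)=\varphi(1)=0.
\]

\begin{lemma}\label{lem:kernel}
There is an absolute constant $\kappa\ge1$ such that, for every binary source, every $\ell\ge2$ and uniform $a$,
\[
\E_a\sum_i\varphi(h_i)\le\kappa\sqrt\ell\,\varphi(h),\qquad \E_a\sum_i\varphi(h_i)^{1/4}\le\kappa\,\ell^{3/4}.
\]
\end{lemma}

\begin{proof}
All constants in this proof are absolute. Assume $0<h<1$, and put $e=1/\varphi(h)$ and $\sigma=2^{-e/4}$, so that $\sigma^2=\sqrt{h(1-h)}$.

\emph{Concentration.} Let $\iota=-\log P(X|Y)$. Let $b=0$ if $h\le1/2$, and $b=1$ otherwise. Given $Y$, the expectation of $(\iota-b)^22^{|\iota-b|/4}$ is a bounded function of $\xi$. For $b=0$ it is $O(\sqrt{1-|\xi|})=O(\sqrt{\eta(\xi)})$. For $b=1$ it is $O(\xi^2)=O(1-\eta(\xi))$. In both cases its average is $O(\sigma^2)$. Taylor's formula gives $\E\exp(y(\iota-h))\le\exp(O(y^2\sigma^2))$ for $|y|\le(\ln2)/4$. Thus $I=-\log P(X^\ell|Y^\ell)$ satisfies
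\begin{equation}\label{eq:tail}
\Pr[|I-\ell h|\ge y]\le2\cdot2^{-\Omega(\min\{y,\,y^2/(\sigma^2\ell)\})}\qquad(y\ge0).
\end{equation}

\emph{Sources that are not yet well polarized.} Let $y_i=|i-\ell h|$ and $m_i=\min\{y_i,y_i^2/(\sigma^2\ell)\}$. If $i>\ell h$, guess $X^\ell$ by looking for a string that is consistent with $U^{i-1}$ and has posterior probability at least $2^{-\ell h-y_i/2}$ given $Y^\ell$. By \eqref{eq:univ},
\[
\E_aP_{e,i}\le\Pr[I>\ell h+y_i/2]+2^{1-y_i/2}.
\]
If $i\le\ell h$, apply (F4) to the event $I\ge\ell h-y_i/2$. This gives
\[
\E_aT_i\le2\,\E_a\delta(P_{U^iY^\ell},\U\times P_{Y^\ell})\le2\Pr[I<\ell h-y_i/2]+2^{1-y_i/4}.
\]
In either case \eqref{eq:par} and \eqref{eq:tail} yield $\E_a[h_i(1-h_i)]=O(2^{-2\gamma m_i})$ for a constant $\gamma>0$. By Markov's inequality, $h_i(1-h_i)>2^{-\gamma m_i}$ has probability $O(2^{-\gamma m_i})$. Hence
\begin{equation}\label{eq:child}
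\E_a\varphi(h_i)=O\big(1/(1+m_i)\big).
\end{equation}
Since $m_i\ge y_i^2/\ell$, the second claim follows from Jensen's inequality and $\sum_i(1+y_i^2/\ell)^{-1/4}=O(\ell^{3/4})$. The sum of \eqref{eq:child} over $i$ is $O(\log\ell+\sigma\sqrt\ell)$. This is $O(\sqrt\ell/e)$ when $e\le8\log\ell$, which proves the first claim in that range.

\emph{Well polarized sources.} Suppose $e>8\log\ell$. Let $\mathcal A_i$ be the set of nonzero $x$ with $(G_ax)^{i-1}=0$. Let $\mathcal A_i'$ be the set of nonzero vectors spanned by the first $i$ rows. Writing $|x|$ for the Hamming weight,
\[
B_i\le\sum_{x\in\mathcal A_i}B^{|x|},\qquad T_i\le\sum_{x\in\mathcal A'_i}T^{|x|}.
\]
For the first bound, subadditivity of the square root gives $B_i\le\sum_{x\in\mathcal A_i}\sum_{x',y}\sqrt{P(x',y)P(x'+x,y)}$, and the inner sum factorizes. For the second, Fourier inversion writes $P(u^{i-1},0|Y^\ell)-P(u^{i-1},1|Y^\ell)$ as $2^{1-i}$ times a signed sum of the products $\prod_j\xi_j^{x_j}$ over a subset of $\mathcal A_i'$. Take absolute values, sum over $u^{i-1}$, and average.

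If $h\le1/2$, then $\ell B\le2^{-e/4}$ by \eqref{eq:par}, and we let $d_i$ be the least weight in $\mathcal A_i$. If $h>1/2$, then $\ell T\le2^{-e/4}$, and we use $\mathcal A_i'$ instead. In both cases $h_i(1-h_i)\le2\cdot2^{-ed_i/4}$, so $\varphi(h_i)\le8\varphi(h)/d_i$.

Put $k=i-1$ in the first case and $k=\ell-i$ in the second, and let $w=\lfloor k/(2\log(\ell+1))\rfloor$. At most $(\ell+1)^w\le2^{k/2}$ vectors have weight at most $w$. So \eqref{eq:univ} gives $\E_a[1/d_i]\le2^{-k/2}+1/(w+1)$. The sum over $i$ is $O(\log^2\ell)=O(\sqrt\ell)$.
\end{proof}

\subsection{One-Way Secret-Key Agreement}\label{sec:bgska}

Alice, Bob and Eve observe the three components of $N$ independent copies of $(X,Y,Z)$. Alice sends a public message $C$, after which she and Bob output $J$-bit strings $S_A$ and $S_B$. We want both $\Pr[S_A\ne S_B]$ and $\delta(P_{S_AZ^NC},\U\times P_{Z^NC})$ to be small. The best asymptotic rate is \cite{AC}
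\begin{equation}\label{eq:skrate}
S_\to=\max\,\big[H(U|Z,V)-H(U|Y,V)\big],
\end{equation}
where $V-U-X-(Y,Z)$ is a Markov chain and the alphabets of $U$ and $V$ are bounded. Throughout we write
\[
R=H(X|Z)-H(X|Y).
\]

The finite-length loss is in general at least of order $\sqrt{Nt}$. Suppose that $X-Y-Z$ is a Markov chain, so that $S_\to=R$, and that $\log\frac{P_{XY|Z}}{P_{X|Z}P_{Y|Z}}$ has positive variance. The conditional independence testing bound (see \cite{HTW}), combined with Cram\'er's lower bound on tail probabilities, shows that error and leakage $2^{-t}$ force $J\le NR-\Omega(\sqrt{Nt})$. This holds for $t$ between a large constant and a small multiple of $N$, whatever the complexity of the protocol.

\subsection{Private Channel Coding}

Here Alice encodes a $J$-bit message $M$ into $N$ uses of a memoryless channel $P_{YZ|X}$, and Bob computes an estimate $\hat M$ from $Y^N$. We ask that the law of $Z^N$ be nearly the same for all messages. This is semantic security \cite{BTV}, and it implies strong secrecy for every message distribution. The secrecy capacity is \cite{CK}
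\begin{equation}\label{eq:cs}
C_s=\max_{V-X-(Y,Z)}\big[I(V;Y)-I(V;Z)\big].
\end{equation}

\subsection{Previous Work and Our Contributions}

After \cite{SRR}, chained polar schemes avoided the second layer of polarization \cite{SV,CBA}; the key agreement scheme of \cite{CBA} uses a short pre-shared secret. The sharpest finite-length guarantees we know come from work without secrecy. Following the erasure-channel result of \cite{FHMV}, large kernels were used in \cite{GRY,WD,Wang} to approach the scaling exponent $2$. A code for compression with side information yields a key agreement scheme through publicly seeded hashing, so we take these works as the benchmark.

\begin{center}\small
\begin{tabular}{lllll}
\hline
 & loss in bits & error & operations & construction\\ \hline
\cite{SRR} & $o(N)$ & stretched exponential & $N\log N$ & not efficient\\
\cite{GRY}, symmetric binary input & $N^{1/2+18\alpha}$ & $\exp(-N^\alpha)$ & $N\log N$ & $N^{O_\alpha(1)}$\\
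\cite{WD}, $\pi+2\rho<1$ & $N^{1-\rho}$ & $\exp(-N^\pi)$ & $N\log N$ & existence proof\\
\cite{Wang}, $2\rho<1$ & $N^{1-\rho}$ & quasi-polynomial & $N\log\log N$ & existence proof\\
this paper & $\sqrt{Nt}\,N^{o(1)}$ & $2^{-t}$ & $N$ & $O(N)$\\ \hline
\end{tabular}
\end{center}

The earlier entries count arithmetic operations, while we count word operations and use lookup tables. Our result covers the whole region $\pi+2\rho<1$ and replaces the fixed slack in the exponent by $O(1/\log\log N)$. It also provides the efficient construction for general channels that was posed as an open question in \cite{GRY}.

We build on several known ideas. Analyzing large kernels through partial distances goes back to \cite{KSU}. Choosing a random-like kernel for each node, and analyzing it by coding and hashing bounds, is the method of \cite{GRY,WD}; Lemma~\ref{lem:kernel} is a version of it that loses only a constant factor. Pruning the tree is the source of the $N\log\log N$ bound in \cite{WDp,Wang}. Protecting polar codes by Reed--Solomon codes appears in \cite{BJE}, and using one outer code per level is generalized concatenation \cite{BZ}. The wiretap scheme draws on invertible extractors and seed reuse \cite{BTV}, on backward-decoded chaining \cite{MHU}, and on the use of source codes with hashing in \cite{Chou}.

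Three further ingredients give the improvement. First, the pruned tree has so few leaves that each can be given its own syndrome, which makes the error small without deepening the tree. Second, a tabulated first kernel of size $\Theta(\log N)$ makes the average depth constant. Third, the entropies in the tree can be computed from only $O(\log^2N)$ numbers per node, because polarization preserves bounded holomorphic test functions.

\section{One-Way Secret-Key Agreement Scheme}\label{sec:ska}

The scheme has a reconciliation layer, based on a pruned polarization tree, and a hashing layer. We first describe the tree for a binary source.

Let $c_1>0$ be a small constant and $A$ a large one. The kernel size at depth $d$ is
\[
\ell_0=\lfloor c_1\log N\rfloor,\qquad
\ell_d=\lceil256\kappa^2\rceil\quad(1\le d\le A\sqrt\lambda),\qquad
\ell_d=\lceil\sqrt\lambda\,\rceil\quad(d>A\sqrt\lambda).
\]
Put $L_d=\ell_0\cdots\ell_{d-1}$, and let $D$ be the least $d$ with $L_d\ge N/\tau$. Then $L_D\le N$ and $D=O(\lambda/\log\lambda)$. Also $8\kappa/\sqrt{\ell_d}\le1/2$ for $d\ge1$.

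Each node $v$ is a binary source with entropy $h_v$, and the root is the given source. Let $\theta=1/(4N)$. Section~\ref{sec:constr} shows how to compute estimates with $|\hat h_v-h_v|\le\theta/4$. We call $v$ \emph{deterministic} if $\hat h_v\le\theta$, \emph{random} if $\hat h_v\ge1-\theta$, and \emph{open} otherwise.

Only open nodes of depth $d<D$ have children. For such a node we try all kernels $G_a$ of size $\ell_d$. We keep one that minimizes, to within a factor $2$, the sum of $\varphi(\hat h_i)^\beta$ over the open children. Here $\beta=1/4$ at the root and $\beta=1$ elsewhere.

\begin{protocol}{Protocol 1: Reconciliation of $n\le N$ copies of a binary source}
\item[Splitting.] The root holds $X^n$. An inner node cuts its bits into groups of $\ell_d$, applies its kernel to each group, and passes the $i$th output bits to its $i$th child. A node of depth $d$ thus holds $n_v=\lfloor n/L_d\rfloor$ bits.
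\item[Message.] Alice sends the bits left over when groups are formed, all bits held by random or open leaves, and the syndrome (F2) of each deterministic leaf.
\item[Decoding.] Bob traverses the tree depth first. Each bit of a node comes with two weights $w(0),w(1)$, which at the root are $w(x)=P(x,y)$. Once the first $i-1$ outputs $u^{i-1}$ of a group are known, its $i$th output gets the weights
\begin{equation}\label{eq:sc}
w'(b)=\sum_{x:\,(Gx)^i=(u^{i-1},b)}\ \prod_jw_j(x_j).
\end{equation}
At a deterministic leaf Bob picks the heavier value of each bit and corrects the result with the syndrome. At the other leaves he reads the bits from the message. After the last child of a node he inverts its kernel.
\end{protocol}

For general $X$, write $X$ as $k=\lceil\log|\mathcal X|\rceil$ bits and treat them in turn, adding the earlier bits to Bob's side information.

The hashing layer needs a seed of linear length. We take it from the key produced so far, so the blocks grow geometrically. Assume $R>0$, and set
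\[
n_*=\lceil6\Delta/R\rceil,\qquad n_1=\lceil8kn_*/R\rceil,\qquad n_{j+1}=\lfloor R(n_1+\dots+n_j)/(8k)\rfloor.
\]

\begin{protocol}{Protocol 2: One-way secret-key agreement}
\item[Step 1.] Alice splits $O(\Delta)$ samples into pairs. Following von Neumann, each unequal pair gives one bit, which records the smaller entry's position. She publishes the first $4kn_1$ of these bits, padding with zeros if there are too few.
\item[Step 2.] The other samples are cut into blocks of lengths $n_1,n_2,\dots$. The last block is shortened to fit, and is dropped if it is then shorter than $n_*$. Protocol~1 is run on each block.
\item[Step 3.] Both parties hash block $j$ to $\lfloor n_jR-2\Delta\rfloor$ bits using (F3). The seed for block $1$ comes from Step~1. The seed for each later block is a prefix of the concatenated earlier hash values. The key is the concatenation of all hash values.
\end{protocol}

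\subsection{Rate, Reliability, Secrecy, and Efficiency}

\begin{theorem}\label{thm:main}
For every finite source $P_{XYZ}$ with $R>0$ there is a constant $c$ such that, for all $N\ge4$ and $1\le t\le N$, there is a deterministic one-way protocol with
\begin{align*}
&\text{Reliability:}&&\Pr[S_A\ne S_B]\le2^{-t},\\
&\text{Secrecy:}&&\delta(P_{S_AZ^NC},\U\times P_{Z^NC})\le2^{-t},\\
&\text{Rate:}&&J\ge NR-\sqrt{Nt}\,(\log N)^c\,2^{c\lambda/\log\lambda}.
\end{align*}
Each party takes $O(N)$ steps, uniformly in $t$ and including the code construction.
\end{theorem}

For $t=\log^2N$ the rate is within $N^{-1/2+O(1/\log\log N)}$ of $R$. For $t=N/(\log N)^{2c+1}$ it still converges to $R$. We begin the proof by bounding the size of the tree.

\begin{lemma}\label{lem:tree}
The tree has $\nu\le\sqrt{N/\tau}\,(\log N)^{O(1)}2^{O(\lambda/\log\lambda)}$ nodes. The number $a_d$ of open nodes of depth $d$ satisfies $a_d/L_d=O(2^{-d/4})$.
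\end{lemma}

\begin{proof}
For an open node, $h_v$ and $1-h_v$ are at least $3\theta/4$. Therefore $\varphi(h_v)=\Omega(1/\log N)$, and $\varphi(\hat h_v)$ is within a factor $2$ of $\varphi(h_v)$. By Lemma~\ref{lem:kernel}, the chosen kernels satisfy
\[
\sum_{i\text{ open}}\varphi(h_i)^{1/4}\le8\kappa\ell_0^{3/4}\ \text{ at the root},\qquad
\sum_{i\text{ open}}\varphi(h_i)\le8\kappa\sqrt{\ell_d}\,\varphi(h_v)\ \text{ elsewhere}.
\]
Let $v$ be an open node of depth $1$, and let $a_d(v)$ count its open descendants of depth $d$. Iterating the second inequality gives
\begin{equation}\label{eq:count}
a_d(v)\le O(\log N)\,\varphi(h_v)\prod_{j=1}^{d-1}8\kappa\sqrt{\ell_j}.
\end{equation}
So $a_d=O(\log^2N)(8\kappa)^d\sqrt{L_d}$. The bound on $\nu\le1+\sum_{d<D}\ell_da_d$ follows, because $L_D\le(N/\tau)\log N$ and $D=O(\lambda/\log\lambda)$.

The fraction $a_d(v)\ell_0/L_d$ is at most $1$, and by \eqref{eq:count} it is $O(2^{-d}\varphi(h_v)\log N)$. It is therefore $O((2^{-d}\varphi(h_v)\log N)^{1/4})$. Averaging over the $\ell_0$ children of the root and using the first inequality, we get
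\[
a_d/L_d=O\big(2^{-d/4}(\log N)^{1/4}\ell_0^{-1/4}\big)=O(2^{-d/4}).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:rec}
For every finite pair $(X,Y)$ and every $n\le N$, Protocol~1 uses a message of fixed length at most $nH(X|Y)+\Delta$ and fails with probability $O(\varepsilon)$. It takes $O(n+\Delta)$ steps, after a deterministic preprocessing of $O(N)$ steps that serves all $n$.
\end{proposition}

\begin{proof}
By the chain rule it suffices to treat binary $X$. We choose $c_0$ so large that $\nu\tau\log^2N\le\Delta$.

\emph{Length.} Entropy is conserved, so $\sum_vh_v/L_{d(v)}=H(X|Y)$, where $v$ runs over the leaves and $d(v)$ is the depth. A random leaf has $h_v\ge1-2\theta$. The random leaves therefore hold at most $nH(X|Y)+1$ bits in total. An open leaf holds at most $N/L_D\le\tau$ bits. A syndrome has $O(\tau\log N)$ bits, and an inner node leaves over fewer than $\log N$ bits. These contributions add up to $O(\nu\tau\log N)=o(\Delta)$.

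\emph{Error.} Consider the run in which Bob is always given the true earlier bits. The actual decoder agrees with this run until its first mistake. In exact arithmetic, $w(b)$ is the joint probability of the value $b$ and the side information of that bit.

Bob uses floating-point numbers with $4\log N+O(1)$ mantissa bits. Nonzero weights are at least $2^{-O(N)}$, so the exponents have $O(\log N)$ bits. Formula \eqref{eq:sc} contains no subtraction. If the logarithms of the weights at depth $d$ are off by at most $r_d$, then $r_{d+1}\le\ell_dr_d+O(2^{\ell_d}N^{-4})$. Hence every weight is correct to within a factor $1+o(1)$.

It follows that each decision at a deterministic leaf is wrong with probability at most $2P_e\le h_v\le1/(2N)$. The decisions at one leaf depend on disjoint sets of samples and are independent. More than $\tau$ of them are wrong with probability at most $\binom N\tau(2N)^{-\tau}\le2^{-\tau}$. There are at most $L_D\le N$ leaves, so the total error is at most $\varepsilon$.

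\emph{Time.} We tabulate the root kernel, its inverse, and all values of \eqref{eq:sc} at the root. For small $c_1$ this takes $2^{O(\ell_0)}\le\sqrt N$ steps, and the root then costs $O(1)$ steps per bit.

An inner node of depth $d\ge1$ costs $2^{O(\ell_d)}$ steps per bit. By Lemma~\ref{lem:tree}, the inner nodes of depth $d$ hold $O(n2^{-d/4})$ bits. For $d\le A\sqrt\lambda$ the kernel size is constant. For larger $d$ we have $2^{O(\ell_d)}\le2^{d/8}$, provided that $A$ is large. The sum over $d$ is thus $O(n)$. The leaves hold at most $n$ bits, so by (F2) they cost $O(n+\nu\tau\log^2N)$ steps. The tree itself is built in $N^{1/2+o(1)}$ steps by Proposition~\ref{prop:constr} below.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use Protocol~2. Every block has length $n_j\ge n_*$ and so yields at least $n_jR/2$ bits. The first $j$ blocks therefore yield at least $4kn_{j+1}$ bits, which is enough for the next seed. The partial sums $n_1+\dots+n_j$ grow geometrically, so there are $O(\log N)$ blocks and $J\ge NR-O(\Delta\log N)$. Reliability and running time follow from Proposition~\ref{prop:rec} and (F3).

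For secrecy, consider first one block of length $n$ with an independent uniform seed. The event $-\log P(X^n|Z^n)\ge nH(X|Z)-\Delta/2$ fails with probability at most $2^{-\tau}$. After we account for the reconciliation message, (F4) applies with entropy parameter $nR-3\Delta/2$. So the hash value is $O(\varepsilon)$-close to uniform and independent of the seed, $Z^n$ and the message, taken jointly.

Since $R>0$, the variable $X$ is not constant. For a suitable constant in Step~1, enough unequal pairs occur except with probability $2^{-\Omega(\Delta)}$. The bits they give are exactly uniform and are independent of all blocks.

Let $E_j$ be Eve's view through block $j$, let $K_j$ be the key produced through block $j$, and put $\delta_j=\delta(P_{K_jE_j},\U\times P_{E_j})$. The last two paragraphs give $\delta_1=O(\varepsilon)$. Block $j+1$ is independent of $(K_j,E_j)$, and its reconciliation message does not depend on the seed. Replace $K_j$ by a uniform string independent of $E_j$, at a cost of $\delta_j$, and apply the one-block bound. That bound holds jointly with the seed, so the seed may remain part of the key. We obtain $\delta_{j+1}\le\delta_j+O(\varepsilon)$, and the final distance is $O(\varepsilon\log N)\le2^{-t}$.
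\end{proof}

\subsection{Achieving the Secret-Key Rate}

\begin{corollary}
For every finite source with $S_\to>0$, Theorem~\ref{thm:main} holds with $R$ replaced by $S_\to$, if Alice may use private randomness.
\end{corollary}

\begin{proof}
Fix a maximizer $P_{UV|X}$ in \eqref{eq:skrate}; it does not depend on $N$. Alice draws $(U,V)$ for each sample and publishes $V^N$. Now apply the theorem to $(U,(Y,V),(Z,V))$.
\end{proof}

\subsection{Code Construction}\label{sec:constr}

It remains to compute the estimates $\hat h_v$. A node is described by the law $\mu$ of its bias, and the law $\mathsf C\mu$ of a child depends only on $\mu$, the kernel and the index. The usual approach merges nearby atoms of $\mu$ \cite{TV}. At our accuracy it keeps $N^{\Omega(1)}$ atoms, so one kernel would cost $N^{\Omega(\ell)}$ steps. We approximate $\mu$ in a weaker metric instead.

Let $\mathcal F$ be the class of functions that are holomorphic and bounded by $1$ in the open unit disc, and $1$-Lipschitz on $(-1,1)$. We extend them continuously to $\pm1$. For finitely supported laws on $[-1,1]$, define
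\[
\operatorname{dist}(\mu,\mu')=\sup_{f\in\mathcal F}\Big|\int f\,d\mu-\int f\,d\mu'\Big|.
\]

\begin{lemma}\label{lem:stable}
For every child of every kernel of size $\ell$, $\operatorname{dist}(\mathsf C\mu,\mathsf C\mu')\le3\ell\operatorname{dist}(\mu,\mu')$.
\end{lemma}

\begin{proof}
Let $p_{ub}$ be the probability that $U^i=(u,b)$ when the input bits are independent with biases $\xi_1,\dots,\xi_\ell$. Then $\int f\,d\mathsf C\mu=\int\Psi\,d\mu^{\otimes\ell}$, where
\[
\Psi=\sum_u(p_{u0}+p_{u1})\,f\Big(\frac{p_{u0}-p_{u1}}{p_{u0}+p_{u1}}\Big).
\]
We claim that $\Psi/3\in\mathcal F$ as a function of any one bias $\xi$, when the others are fixed in $[-1,1]$. The lemma then follows by changing $\mu$ to $\mu'$ one coordinate at a time.

Write $p_{ub}=\alpha_{ub}(1+\xi)/2+\beta_{ub}(1-\xi)/2$. The coefficients are nonnegative and $\sum\alpha_{ub}=\sum\beta_{ub}=1$. For complex $\xi$ with $|\xi|<1$, the number $w=(1+\xi)/(1-\xi)$ has positive real part. Suppose that neither $p_{u0}$ nor $p_{u1}$ vanishes identically. In
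\[
\frac{p_{u0}}{p_{u1}}=\frac{\alpha_{u0}w+\beta_{u0}}{\alpha_{u1}w+\beta_{u1}},
\]
the arguments of both numerator and denominator lie between $0$ and $\arg w$. So the quotient has positive real part, and $f$ is evaluated inside the disc. If $p_{u0}$ or $p_{u1}$ vanishes identically, the term is $(p_{u0}+p_{u1})f(\pm1)$ or zero. Thus $\Psi$ is holomorphic, and $|\Psi|\le(|1+\xi|+|1-\xi|)/2\le2$.

For real $x,y\ge0$, the partial derivatives of $(x+y)f(\frac{x-y}{x+y})$ are bounded by $\sup|f|+2\sup|f'|\le3$, with suprema over $(-1,1)$. Since $\sum_{u,b}|dp_{ub}/d\xi|\le1$, the function $\Psi$ is $3$-Lipschitz on the real interval.
\end{proof}

\begin{lemma}\label{lem:compress}
Given a finitely supported law $\mu$ with rational data, one can find a law $\mu'$ with $\operatorname{dist}(\mu,\mu')\le N^{-7}$ that has $O(\log^2N)$ atoms, whose positions and weights have $O(\log N)$ bits. The time is polynomial in $\log N$ and the size of the input.
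\end{lemma}

\begin{proof}
Let $\gamma=2^{-\lceil9\log N\rceil}$. Move each atom to a nearest multiple of $\gamma$ in $[-1+\gamma,1-\gamma]$. By the Lipschitz condition this costs at most $\gamma$. Now distribute the atoms among the $O(\log N)$ intervals $\pm[1-2^{-j},1-2^{-j-1}]$, $j\ge0$, that cover this range.

The half-length of each interval is one third of the distance from its midpoint to the unit circle. By Cauchy's estimate, every $f\in\mathcal F$ is within $2\cdot3^{-q}$ of a polynomial of degree less than $q$ on the interval. By Carath\'eodory's theorem, the part of the measure in the interval can be replaced by a nonnegative measure on at most $q$ of its atoms with the same moments of orders $0,\dots,q-1$. This is a basic solution of a linear program and is found in polynomial time. Take $q=\lceil9\log N\rceil$. Finally, round the weights to multiples of $\gamma$, keeping them nonnegative with sum $1$. The total cost is $O(\gamma\log^2N)$.
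\end{proof}

\begin{proposition}\label{prop:constr}
The tree, with estimates satisfying $|\hat h_v-h_v|\le\theta/4$ for all nodes and all candidate children, can be built deterministically in $N^{1/2+o(1)}$ steps.
\end{proposition}

\begin{proof}
Approximate the law at the root to within $N^{-7}$, using at most $|\mathcal Y|$ atoms. At each inner node, compute the laws of all children under all $G_a$ by enumerating $\ell_d$-tuples of atoms, and compress them by Lemma~\ref{lem:compress}. By Lemma~\ref{lem:stable}, each computed law is within
\[
(D+1)\,3^DL_D\,N^{-7}\le N^{-3}
\]
of the true one, since $3^D\le L_D^2\le N^2$.

Let $\tilde\eta(\xi)=\eta((1-N^{-2})\xi)$. By \eqref{eq:eta} it is holomorphic and bounded by $2$ in the disc. On $[-1,1]$ it is $O(\log N)$-Lipschitz and differs from $\eta$ by $O(N^{-2}\log N)$. Integrating it numerically against the computed law therefore gives $h_v$ to within $o(\theta)$.

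The root costs $2^{O(\ell_0)}(\log N)^{O(1)}\le\sqrt N$ steps if $c_1$ is small. Every other inner node has $\ell_d=O(\sqrt{\log N})$ and costs $(\log N)^{O(\ell_d)}=N^{o(1)}$ steps. By Lemma~\ref{lem:tree}, whose proof uses only the accuracy of the estimates, there are $N^{1/2+o(1)}$ nodes.
\end{proof}

\section{Private Channel Coding Scheme}\label{sec:pcc}

Fix a wiretap channel and an input distribution $P_X$ with $R=I(X;Y)-I(X;Z)>0$. We only use inputs in the support of $P_X$. The plan is to send nearly i.i.d.\ blocks, and to hide the reconciliation message of each block in the next, shorter one. This requires three components.

\emph{Shaping.} For a block of length $n$ let $b=\lfloor nH(X)-\Delta\rfloor$. Arithmetic coding with $O(\log N)$-bit registers \cite{WNC} partitions $[0,1)$ into intervals indexed by the strings $x^n$. With relative rounding error $O(N^{-2})$ per symbol, their lengths are within a factor $2$ of $P_X^n(x^n)$. Passing from a point to its string, or from a string to its left endpoint, takes $O(n+\log N)$ steps and involves $O(n+\log N)$ binary digits.

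To shape a $b$-bit string $V$, append fresh random bits, read the result as a point of $[0,1)$, and output its string $X^n$. To invert, take the first $b$ bits of the left endpoint. If $V$ is uniform, the law of $X^n$ is at most $2P_X^n$ pointwise. Inversion then fails with probability $O(\varepsilon)$. Indeed, except with probability $2^{1-\tau}$ the interval has length at most $2^{1-b-\Delta/2}$. The intervals this short that have a multiple of $2^{-b}$ in their interior have total length at most $2^{1-\Delta/2}$.

\emph{Blocks.} An \emph{ordinary} block of length $n$ carries a payload $Q$ of $r=\lfloor nH(X|Z)-3\Delta\rfloor$ bits. A \emph{final} block carries $r=\lfloor nR-4\Delta\rfloor$ bits. Shorter payloads are padded with zeros. A block uses a seed $(s,s')$ of $O(n)$ bits and a private uniform string $F$ of $b-r$ bits. Alice shapes and transmits
\begin{equation}\label{eq:block}
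V=\big(Q\oplus s'\oplus g_s(F),\ F\big).
\end{equation}
Let $C$ be the message of Protocol~1 for the transmitted $X^n$. We give Eve $E=Z^n$ for an ordinary block and $E=(Z^n,C)$ for a final block.

\emph{An auxiliary code.} Since $I(X;Y)>0$, two inputs have different output laws for Bob. With $O(\log N)$ repetitions they convey one bit with error at most $N^{-2}$. Concatenate this with a Reed--Solomon code over $\F_p$ that corrects $\tau$ errors. For $\Delta\le m\le O(\Delta\log N)$, this sends $m$ bits with $O(m\log N)$ channel uses, $O(m\log^2N)$ steps and error at most $2^{-\tau}$. It offers no secrecy.

Transmission proceeds in \emph{stages}. A stage with parameter $n_1$ has $q=O(\log N)$ ordinary blocks, with lengths
\[
n_{j+1}=\Big\lceil\frac{n_jH(X|Y)+4\Delta+1}{H(X|Z)}\Big\rceil\le\rho n_j+O(\Delta),\qquad \rho=\frac{H(X|Y)}{H(X|Z)}<1.
\]
We choose $q$ with $\rho^{q-1}N\le1$, so that $n_q=O(\Delta)$. One final block of length $\lceil(n_qH(X|Y)+5\Delta+1)/R\rceil=O(\Delta)$ follows. By Proposition~\ref{prop:rec}, each block after the first can carry the reconciliation message of its predecessor.

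Put $\Lambda=\Delta\lceil\log N\rceil$. There is an integer constant $c_2$ such that a stage with $n_1\ge\Lambda$ needs at most $c_2n_1$ seed bits and at most $n_1/(1-\rho)+c_2\Lambda$ channel uses, including the auxiliary code for the last reconciliation message. We allot it that many uses, rounded down, and fill idle uses with a fixed symbol.

\begin{protocol}{Protocol 3: Private channel coding, for $I(X;Z)>0$}
\item[Start.] Alice draws a \emph{pool} of $c_2\Lambda$ uniform bits and sends it with the auxiliary code.
\item[Stage.] She takes the largest $n_1$ for which the pool has $c_2n_1$ bits and the stage fits in the remaining channel uses, and stops if $n_1<\Lambda$. The seeds are disjoint segments of the pool. The first payload is the next part of the message. Every other payload is the reconciliation message of the preceding block. The reconciliation message of the final block is sent with the auxiliary code.
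\item[Update.] After the stage, its strings $F$ are appended to the pool. Nothing is removed from the pool.
\item[Decoding.] Bob treats the stages in order, and the blocks of each stage in reverse order. From $C$ and $Y^n$ he finds $X^n$, then $V$, and then $F$ and $Q$ by \eqref{eq:block}.
\end{protocol}

\subsection{Rate, Reliability, Secrecy, and Efficiency}

\begin{theorem}\label{thm:pcc}
For every finite wiretap channel and input distribution with $R>0$ there is a constant $c$ such that, for all $N\ge4$ and $1\le t\le N$, there is a code of length $N$ with
\begin{align*}
&\text{Reliability:}&&\Pr[\hat M\ne M]\le2^{-t}\quad\text{for uniform }M,\\
&\text{Secrecy:}&&\delta(P_{Z^N|M=m},P^*)\le2^{-t}\quad\text{for one law $P^*$ and all }m,\\
&\text{Rate:}&&J\ge NR-\Gamma_c.
\end{align*}
It uses no public channel and no shared randomness. Construction, encoding and decoding take $O(N)$ steps. If $I(X;Z)>0$, the reliability bound holds for each message. If $I(X;Z)=0$, the encoder is deterministic.
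\end{theorem}

\begin{proof}
Suppose first that $I(X;Z)>0$, and fix the message.

\emph{Rate and time.} A stage adds at least $n_1I(X;Z)$ bits to the pool. As long as the pool is what limits $n_1$, it therefore grows by a constant factor. Once the number of channel uses is the limit, at most one more stage takes place and $O(\Lambda)$ uses remain. So there are $O(\log N)$ stages and $O(\log^2N)$ blocks. A stage carries
\[
n_1H(X|Z)-O(\Delta)=R\,\frac{n_1}{1-\rho}-O(\Delta)
\]
message bits, and the start costs $O(\Lambda\log N)$ uses. Hence $J\ge NR-O(\Delta\log^2N)$. The total time is $O(N+\Delta\log^3N)=O(N)$.

\emph{Reliability.} At the beginning of each stage the pool is uniform. The payload of a block is a function of the message and of the seeds and private bits of earlier blocks \emph{in the same stage}. It is therefore independent of the block's own seed. Because of the mask $s'$, the string $V$ is uniform, so the law of $X^n$ is at most $2P_X^n$. Reconciliation and inversion thus fail with probability $O(\varepsilon)$ per block. A union bound completes the estimate.

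\emph{Secrecy of one block.} Let $V$ be uniform, and let $P_E$ be the resulting law of $E$. The event
\[
\mathcal G=\Big\{\log\frac{P(Z^n|X^n)}{P_Z^n(Z^n)}\le nI(X;Z)+\Delta/2\Big\}
\]
fails with probability at most $2^{1-\tau}$, and
\[
\Pr[V=v,Z^n=z,\mathcal G]\le2^{-b+nI(X;Z)+\Delta/2}P_Z^n(z).
\]
So (F4) applies with $k=nH(X|Z)-3\Delta/2-1$ for an ordinary block, and with $k=nR-5\Delta/2-1$ for a final block. In both cases $r-k\le-\Delta$.

The family $f_s(V_1,V_2)=V_1\oplus g_s(V_2)$ is two-universal. Its value is uniform and independent of $s$. Given $s$ and $f_s(V)=Q\oplus s'$, the string $V$ is distributed as in \eqref{eq:block}. Since $Q\oplus s'$ is uniform, (F4) says that for every fixed payload $Q$,
\begin{equation}\label{eq:oneblock}
\E_{s,s'}\,\delta(P_{E|Q,s,s'},P_E)=O(\varepsilon).
\end{equation}

\emph{Secrecy of the code.} Let $E_0$ be the initial pool, and let $E_1,E_2,\dots$ be Eve's variables for the blocks in the order of encoding. Her channel output can be simulated from these. Given everything generated before block $j$, the law of $E_j$ depends only on that block's payload and seed. The seed is uniform and independent of the payload. By \eqref{eq:oneblock} and convexity,
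\[
\delta(P_{E_0\cdots E_j},P_{E_0\cdots E_{j-1}}\times P_{E_j})=O(\varepsilon),
\]
where $P_{E_j}$ is the law in \eqref{eq:oneblock} and does not depend on the message. Applying this from the last block to the first shows that $(E_0,E_1,\dots)$ is within $O(\varepsilon\log^2N)\le2^{-t}$ of a fixed product law.

\emph{The case $I(X;Z)=0$.} Now all inputs we use have the same output law for Eve, so secrecy is perfect. Let $M$ be uniform. Take the initial pool from $M$, and enlarge the pool by the message bits of each stage instead of the strings $F$. A stage then adds $\Omega(n_1)$ bits. After increasing $c_2$, we can also take the strings $F$ and the fresh shaping bits from further disjoint segments of the pool. The pool is uniform and independent of the message bits of the current stage. The arguments for rate, time and reliability therefore apply unchanged, and the encoder draws no random bits.
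\end{proof}

\subsection{Achieving the Secrecy Capacity}

\begin{corollary}
For every finite wiretap channel with $C_s>0$, the reliability, secrecy, rate and time bounds of Theorem~\ref{thm:pcc} hold with $C_s$ in place of $R$. Every discrete memoryless channel of positive capacity $C_0$ has codes with $J\ge NC_0-\Gamma_c$ and average error at most $2^{-t}$ that are constructed, encoded and decoded deterministically in $O(N)$ steps.
\end{corollary}

\begin{proof}
For the first statement, fix a maximizer in \eqref{eq:cs} and let Alice simulate $P_{X|V}$ in front of the channel. For the second, take $Z$ constant and $P_X$ capacity achieving.
\end{proof}

\section{Discussion}\label{sec:disc}

Our bounds leave two natural questions open.

\subsection{The Remaining Factor in the Rate Loss}

The converse in Section~\ref{sec:bgska} has order $\sqrt{Nt}$, and we exceed it by a factor $N^{O(1/\log\log N)}$. This factor is essentially the term $(8\kappa)^D$ in Lemma~\ref{lem:tree}. Each level of the tree loses a constant, and our kernels are processed by enumeration, so even polynomial time would only allow kernels of logarithmic size.

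\begin{question}
Is there a polynomial-time one-way protocol with loss $O(\sqrt{Nt})$, or even $\sqrt{Nt}\,(\log N)^{O(1)}$, for every source?
\end{question}

We have not been able to prove or disprove this. In particular, we obtain the optimal scaling exponent but not the optimal second-order term.

\subsection{Fixed Gaps and Bit Complexity}

At a fixed gap to capacity our error is $2^{-N/(\log N)^{O(1)}}$. In that regime, concatenation with linear-time outer codes \cite{GI} gives error $2^{-\Omega(N)}$, with a running time whose constant grows as the gap shrinks. Our linear time bound also relies on word operations and tables, and the constants in it are large.

\begin{question}
Can the optimal rates be approached by Boolean circuits of size $O(N)$, with a constant that does not depend on the gap and with exponentially small error?
\end{question}

\subsection{Conclusion}

One-way secret-key agreement and private channel coding at the optimal rates are possible in linear time, from the description of the source or channel to the final output. The gap to these rates can be as small as $N^{-1/2+o(1)}$, and no symmetry, degradedness or pre-shared seed is required.

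\begin{thebibliography}{99}\small
\bibitem{AC} R.~Ahlswede and I.~Csisz\'ar, Common randomness in information theory and cryptography I, \emph{IEEE Trans. Inf. Theory} 39 (1993).
\bibitem{BJE} M.~Bakshi, S.~Jaggi and M.~Effros, Concatenated polar codes, arXiv:1001.2545.
\bibitem{BTV} M.~Bellare, S.~Tessaro and A.~Vardy, Semantic security for the wiretap channel, CRYPTO 2012.
\bibitem{BZ} E.~L.~Blokh and V.~V.~Zyablov, Coding of generalized concatenated codes, \emph{Probl. Inf. Transm.} 10 (1974).
\bibitem{Chou} R.~A.~Chou, Explicit wiretap channel codes via source coding, universal hashing, and distribution approximation, when the channels' statistics are uncertain, arXiv:2002.01924.
\bibitem{CBA} R.~A.~Chou, M.~R.~Bloch and E.~Abbe, Polar coding for secret-key generation, arXiv:1305.4746.
\bibitem{CK} I.~Csisz\'ar and J.~K\"orner, Broadcast channels with confidential messages, \emph{IEEE Trans. Inf. Theory} 24 (1978).
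\bibitem{Die} M.~Dietzfelbinger, Universal hashing and $k$-wise independent random variables via integer arithmetic without primes, STACS 1996.
\bibitem{FHMV} A.~Fazeli, S.~H.~Hassani, M.~Mondelli and A.~Vardy, Binary linear codes with optimal scaling: polar codes with large kernels, arXiv:1711.01339.
\bibitem{Fur} M.~F\"urer, How fast can we multiply large integers on an actual computer?, arXiv:1402.1811.
\bibitem{GG} J.~von zur Gathen and J.~Gerhard, \emph{Modern Computer Algebra}, Cambridge University Press.
\bibitem{GI} V.~Guruswami and P.~Indyk, Linear-time encodable/decodable codes with near-optimal rate, \emph{IEEE Trans. Inf. Theory} 51 (2005).
\bibitem{GRY} V.~Guruswami, A.~Riazanov and M.~Ye, Ar{\i}kan meets Shannon: polar codes with near-optimal convergence to channel capacity, arXiv:1911.03858.
\bibitem{HTW} M.~Hayashi, H.~Tyagi and S.~Watanabe, Secret key agreement: general capacity and second-order asymptotics, arXiv:1411.0735.
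\bibitem{KSU} S.~B.~Korada, E.~\c{S}a\c{s}o\u{g}lu and R.~Urbanke, Polar codes: characterization of exponent, bounds, and constructions, arXiv:0901.0536.
\bibitem{MHU} M.~Mondelli, S.~H.~Hassani and R.~Urbanke, How to achieve the capacity of asymmetric channels, \emph{IEEE Trans. Inf. Theory} 64 (2018).
\bibitem{Ren} R.~Renner, \emph{Security of Quantum Key Distribution}, PhD thesis, ETH Zurich, 2005.
\bibitem{SV} E.~\c{S}a\c{s}o\u{g}lu and A.~Vardy, A new polar coding scheme for strong security on wiretap channels, ISIT 2013.
\bibitem{SRR} D.~Sutter, J.~M.~Renes and R.~Renner, Efficient one-way secret-key agreement and private channel coding via polarization, arXiv:1304.3658.
\bibitem{TV} I.~Tal and A.~Vardy, How to construct polar codes, arXiv:1105.6164.
\bibitem{Wang} H.-P.~Wang, \emph{Complexity and Second Moment of the Mathematical Theory of Communication}, PhD thesis, arXiv:2107.06420.
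\bibitem{WDp} H.-P.~Wang and I.~Duursma, Log-logarithmic time pruned polar coding, arXiv:1905.13340.
\bibitem{WD} H.-P.~Wang and I.~Duursma, Polar codes' simplicity, random codes' durability, arXiv:1912.08995.
\bibitem{WNC} I.~H.~Witten, R.~M.~Neal and J.~G.~Cleary, Arithmetic coding for data compression, \emph{Commun. ACM} 30 (1987).
\end{thebibliography}

\end{document}
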